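\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Extensive chaos in the cubic--quintic Ginzburg--Landau equation:\\
positive entropy per unit volume in every dimension $d\ge2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the unforced cubic--quintic complex Ginzburg--Landau equation has positive topological entropy per unit volume in every space dimension $d\ge2$. This holds for an open set of coefficients that accumulates at the variational case. On every sufficiently large periodic cube, the entropy is bounded below by a constant times the volume. The earlier result of Turaev and Zelik concerns one space dimension and requires a term that breaks the phase symmetry. Our solutions are lattices of weakly interacting pulses, in which pairs of pulses follow a heteroclinic cycle. The times of the transitions are used to set the phases of the pulses, and the phases are used to stop the lattice from drifting in any direction. The proof involves no numerical computation.
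\end{abstract}

\section{Introduction}

Simulations of dissipative partial differential equations (PDEs) on large domains often display disorder in both space and time. Such chaos is called extensive when information is produced at a rate proportional to the volume. Collet and Eckmann \cite{CE} made this precise by defining the topological entropy per unit volume. If $n_\delta(L,t)$ is the largest number of solutions on the global attractor that can be distinguished with accuracy $\delta$ on $[0,L]^d\times[0,t]$, this quantity is
\begin{equation}\label{eq:entropy}
 h=\lim_{\delta\to0}\ \limsup_{L,t\to\infty}\ \frac{\log n_\delta(L,t)}{L^d\,t}.
\end{equation}
It is finite under general dissipativity assumptions \cite{CE,Zelik}. Showing that it is positive for a given equation is a different problem, and few examples are known.

In this paper, we solve this problem in all dimensions $d\ge2$ for the cubic--quintic complex Ginzburg--Landau equation
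\begin{equation}\label{eq:CGL}
 u_t=\lambda_0\Delta u+\lambda_1u+\lambda_3|u|^2u+\lambda_5|u|^4u,\qquad x\in\R^d,
\end{equation}
with complex coefficients. This is the standard amplitude equation for a weakly subcritical oscillatory instability, and a basic model for dissipative solitons \cite{AK,TF}. For real coefficients it is a gradient flow, and its entropy on a periodic cube is zero. We construct an open set of coefficients, with points arbitrarily close to real ones, for which
\[
 \log n_\delta(L,t)\ge h_0L^dt
\]
for some $\delta,h_0>0$ and all large $L$ and $t$ (Theorem~\ref{thm:main}). The solutions that we count are $L$-periodic, so the bound applies both to $\R^d$ and to large tori.

We start from a lattice of well-separated stationary pulses. A fixed-point argument on the whole time axis reduces the PDE to ordinary differential equations for their positions and phases. An isolated pair of pulses has a heteroclinic cycle of four saddles. A second pair, placed further away, acts on the first as a weak periodic force, and the transitions along the cycle persist at times given by the zeros of a Melnikov function. We obtain these transitions from a projected boundary value problem on one time step, with bounds that do not depend on the number of pulses. The freedom to make a tour of the cycle or to rest produces the entropy.

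The main difficulty is that \eqref{eq:CGL} is translation invariant, so nothing holds the pulses in place. The motion of a pair along its own axis can be corrected by a choice between two heteroclinic orbits. In dimension $d\ge2$, the pair can also rotate and slide sideways, and its internal dynamics has no effect on these motions. We correct them through the forces exerted by other pairs. The sign of such a force depends on a relative phase, which can be prescribed by choosing among the zeros of the Melnikov function. The forces are not reciprocal, and this allows us to steer the two ends of each bond independently.

The closest earlier work is that of Turaev and Zelik \cite{TZ}, who proved $h>0$ for $d=1$ after adding a small constant force to \eqref{eq:CGL}. That force breaks the symmetry $u\mapsto e^{i\theta}u$ and makes a single pair chaotic. The idea of stopping the drift by selecting symbol sequences is theirs. Positive entropy was also obtained for the one-dimensional Swift--Hohenberg equation with a space-time periodic force \cite{ZM}, and for specially constructed reaction--diffusion systems on $\R^d$ \cite{MZ}. Both results are modelled on the coupled map lattices of \cite{BS}. We are not aware of an earlier proof for a standard Euclidean-invariant model in dimension $d\ge2$.

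Several of our tools are classical. The reduction to equations for interacting pulses follows \cite{Sandstede,Ei,ZM}, and we include a short proof of the version that we need. The two-pulse equations and their phase portrait are known from \cite{VKR,TVZ}; for a recent study of planar pulse interactions, see \cite{TL}. The one-step boundary value problem is a form of Lin's method \cite{Lin}. For the real ground state, we rely on the results of Lewin and Rota Nodari \cite{LRN}.

Section~\ref{sec:setup} introduces the pulses and their interaction coefficients, and Section~\ref{sec:reduction} derives the lattice equations. The heteroclinic cycle is described in Section~\ref{sec:pair}. Section~\ref{sec:step} treats one time step, and Section~\ref{sec:several} combines the steps into a general criterion for extensive chaos. We apply this criterion to \eqref{eq:CGL} in Section~\ref{sec:application}. Appendix~\ref{app:jacobian} contains the computation of a Jacobian.

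\section{Functional analytic setup}\label{sec:setup}

In this section, we state the assumptions on a single pulse and define the constants that govern the interaction of two pulses. Fix $d\ge2$ and consider
\begin{equation}\label{eq:PDE}
 u_t=G(u):=a(\Delta-p^2)u+\cN(u),\qquad p=1+i\gamma,
\end{equation}
where $\gamma\in\R$, $\Re a>0$, $\Re(ap^2)>0$, and $\cN(u)/u$ is a complex polynomial in $|u|^2$ without constant term. Function spaces are regarded as real vector spaces, with the pairing $\langle f,g\rangle=\Re\int_{\R^d}f\bar g$. We write $e_1,\dots,e_d$ for the standard basis of $\R^d$. Our first assumption is the following.

\begin{itemize}
\item[(H1)] Equation \eqref{eq:PDE} has a radial steady state $\phi$ that tends to zero at infinity and satisfies $\sup_{|x|\ge1}|\phi(x)|<|\phi(0)|$. On bounded uniformly continuous functions, the only spectrum of $DG(\phi)$ on the imaginary axis is the eigenvalue $0$, with algebraic multiplicity $d+1$.
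\end{itemize}

The kernel of $DG(\phi)$ is spanned by $i\phi,-\partial_1\phi,\dots,-\partial_d\phi$. Let $\psi_0,\psi_1,\dots,\psi_d$ be the dual basis of the adjoint kernel. By symmetry, $\psi_0$ is radial and $\psi_m$ is $x_m$ times a radial function that is independent of $m\ge1$. By the usual decay estimates, $\phi$, the $\psi_k$, and their derivatives are $O(e^{-0.9|x|})$.

Let $g_p$ be the decaying fundamental solution of $-\Delta+p^2$. At infinity, it is asymptotic to a nonzero multiple of $|x|^{-(d-1)/2}e^{-p|x|}$. Hence, for $f=O(e^{-2|x|})$,
\begin{equation}\label{eq:farfield}
 \lim_{\varrho\to+\infty}\frac{(g_p*f)(\varrho e_1)}{g_p(\varrho e_1)}=\int_{\R^d}e^{px_1}f(x)\,dx .
\end{equation}
Applying this to $a\phi=g_p*\cN(\phi)$ and to its derivatives gives
\begin{equation}\label{eq:tail}
 \partial^{\mathbf k}\phi(x)=|x|^{-(d-1)/2}e^{-p|x|}\bigl(K(-px/|x|)^{\mathbf k}+o(1)\bigr)
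\end{equation}
for every multi-index $\mathbf k$. Here $K\ne0$. Indeed, $\phi$ solves a linear radial equation with an exponentially decaying potential, and a nonzero solution of such an equation cannot be $o(g_p)$.

For $k=0,1$, set $\beta_k=\int e^{px_1}\overline{D\cN(\phi)^*\psi_k}\,dx$. Then
\begin{equation}\label{eq:beta}
 \bigl\langle D\cN(\phi)(ze^{px_1}),\psi_k\bigr\rangle=\Re(\beta_kz),\qquad z\in\C,
\end{equation}
while the left-hand side vanishes for $k\ge2$. Our second assumption is
\begin{itemize}
\item[(H2)] $\beta_1\ne0$.
\end{itemize}
Since $a\bar\psi_k=g_p*\overline{D\cN(\phi)^*\psi_k}$, formula \eqref{eq:farfield} gives
\begin{equation}\label{eq:mu}
 \mu=\alpha+i\omega:=\frac{\beta_0}{\beta_1}
 =\lim_{\varrho\to+\infty}\frac{\bar\psi_0(\varrho e_1)}{\bar\psi_1(\varrho e_1)} .
\end{equation}
The lattice equations will depend only on the three real numbers $\gamma,\alpha,\omega$. In Sections~\ref{sec:reduction}--\ref{sec:several}, we assume (H1), (H2), $\gamma>0$ and $\alpha>0$.

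\section{Reduction to a lattice system via a fixed-point argument}\label{sec:reduction}

We now place pulses on a subset of $r\Z^d$ and derive their equations of motion as $r\to\infty$.

\subsection{The pulse lattice}

For $v\in\Z^d$, let $n(v)\in\{0,\dots,4\}$ be the residue of $v_1+\dots+v_d$ modulo $5$, and let $V=\{v:n(v)\ne4\}$. We write $v\sim v'$ if $v,v'\in V$ and $|v-v'|=1$. Let $N$ be a positive multiple of $20$ and let $L=Nr$. Sequences indexed by $V$ are $N$-periodic in each direction, and solutions of \eqref{eq:PDE} are $L$-periodic. We use the supremum norm for both. \emph{All constants below are independent of $N$.}

Choose $\sigma=\sigma(r)\in[0,2\pi/\gamma)$ such that $i\beta_1Ke^{-i\gamma(r+\sigma)}>0$, and set
\[
 \eps=|\beta_1K|\,r^{-(d-1)/2}e^{-r-\sigma}.
\]
For $q=(\theta_v,\xi_v)_{v\in V}$, with $\theta_v\in\R$ and $\xi_v\in\R^d$, define
\[
 x_v=rv+\sigma n(v)(1,\dots,1)+\xi_v,\qquad
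 \phi_v=e^{i\theta_v}\phi(\cdot-x_v),\qquad U(q)=\sum_{v\in V}\phi_v .
\]
For $v\sim v'$ and bounded $\xi$, we have $|x_{v'}-x_v|=r+\sigma+(v'-v)\cdot(\xi_{v'}-\xi_v)+O(1/r)$. Accordingly, we put
\[
 z_{vv'}=\exp\bigl(-p\,(v'-v)\cdot(\xi_{v'}-\xi_v)+i(\theta_{v'}-\theta_v)\bigr).
\]
The limiting lattice system $\dot q=\cF_\infty(q)$ is
\begin{equation}\label{eq:lattice}
 \dot\theta_v=\sum_{v'\sim v}\Im(\mu z_{vv'}),\qquad
 \dot\xi_v=\sum_{v'\sim v}\Im(z_{vv'})\,(v'-v).
\end{equation}

Fix $K_*>0$ and let $Q=\{q:|\xi_v\cdot e_m|\le K_*\text{ for all }v,m\}$. In this section, constants may depend on $K_*$. Define
\[
 (\Psi(q)w)_{v,k}=\langle w,e^{i\theta_v}\psi_k(\cdot-x_v)\rangle,\qquad
 A(q)=DG(U(q))-DU(q)\Psi(q).
\]

\begin{lemma}[{\bf Defect bound}]\label{lem:defect}
On $Q$, the map $q\mapsto G(U(q))$ and its first two derivatives are $O(\eps)$. As $r\to\infty$, $\eps^{-1}\Psi(q)G(U(q))\to\cF_\infty(q)$ in $C^1(Q)$.
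\end{lemma}

\begin{proof}
We have $G(U)=\cN(U)-\sum_v\cN(\phi_v)$. Given $x$, let $x_v$ be the nearest center, and set $y=x-x_v$ and $S=\sum_{v'\ne v}|\phi_{v'}(x)|$. By \eqref{eq:tail}, $S\le C\eps e^{1.1|y|}$ and $|\phi_v(x)|+S\le Ce^{-0.9|y|}$. Thus
\[
 |G(U)(x)|\le C(|\phi_v(x)|+S)^2S\le C\eps .
\]
Differentiation in $q$ replaces pulses by their derivatives, which obey the same bounds.

Centers that are not neighbors of $x_v$ lie at distance at least $\sqrt2\,r-C$ from it. Therefore, uniformly for bounded $y$, \eqref{eq:tail} and the choice of $\sigma$ give
\[
 \eps^{-1}G(U)(x_v+y)=e^{i\theta_v}D\cN(\phi(y))\Bigl(-\frac i{\beta_1}\sum_{v'\sim v}z_{vv'}e^{p(v'-v)\cdot y}\Bigr)+o(1).
\]
The same holds after one differentiation in $q$. The conclusion follows from dominated convergence, \eqref{eq:beta}, and rotational symmetry.
\end{proof}

\begin{lemma}[{\bf Linear bounds}]\label{lem:green}
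There is $\kappa>0$ such that, for large $r$ and $q\in Q$, the equation $\dot w=A(q)w$ has an exponential dichotomy whose Green function $\Gamma(q;t)$ satisfies
\[
 \|D_q^k\Gamma(q;t)\|\le Ce^{-2\kappa|t|}\quad(k=0,1,2),\qquad \int_\R\Gamma(q;t)\,dt=-A(q)^{-1}.
\]
\end{lemma}

\begin{proof}
For $v\in V$, let $A_v$ be $DG(\phi_v)$ minus its spectral projection at zero. For $v\notin V$, let $A_v=a(\Delta-p^2)$. By (H1), these operators have no spectrum in some strip $|\Re\lambda|\le3\kappa$.

Take a smooth partition of unity $(\chi_v)_{v\in\Z^d}$ at scale $r$, with $\chi_v$ supported in $|x-rv|_\infty\le0.6r$. Take also cutoffs $\tilde\chi_v$ at scale $r$ that equal one for $|x-rv|_\infty\le0.7r$ and vanish for $|x-rv|_\infty\ge0.8r$. For $\lambda$ in a bounded part of the strip, consider
\[
 f\mapsto\sum_{v\in\Z^d}\tilde\chi_v(A_v-\lambda)^{-1}(\chi_vf).
\]
This operator is bounded from $C^0$ to $C^1$. The commutators of $\Delta$ with the cutoffs are $O(1/r)$ from $C^1$ to $C^0$. All other errors involve the tail of a pulse, or of an adjoint function, at distance at least $r/10$ from its center. The operator is therefore a right inverse of $A(q)-\lambda$ on $C^0$, and a left inverse on $C^1$, up to errors $O(1/r)$. So $A(q)-\lambda$ is invertible with a uniform bound.

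Since $A(q)-a\Delta$ is uniformly bounded, the usual sectorial estimate holds for large $|\lambda|$. The contour integrals for the stable and unstable parts of the semigroup \cite{Henry} now give the bound on $\Gamma$. They also give the bounds on its derivatives, because $D_qA$ and $D_q^2A$ are uniformly bounded.
\end{proof}

\subsection{The reduced vector field}

\begin{proposition}[{\bf Lattice reduction}]\label{prop:reduction}
For large $r$, there are a Lipschitz vector field $\cF$ and a map $W=O(\eps)$ with the following properties. If $\dot q=\eps\cF(q)$ and $q(t)\in Q$ on a time interval, then $U(q)+W(q)$ solves \eqref{eq:PDE} on that interval. Moreover, the supremum and the Lipschitz constant of $\cF-\cF_\infty$ on $Q$ tend to zero as $r\to\infty$.
\end{proposition}

\begin{proof}
Set $\cN_2(q,w)=\cN(U+w)-\cN(U)-D\cN(U)w$. The function $u=U(q)+w$ solves \eqref{eq:PDE} whenever
\begin{equation}\label{eq:qw}
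 \dot q=\Psi(q)w,\qquad \dot w=A(q)w+G(U(q))+\cN_2(q,w).
\end{equation}
We compose the coefficients of \eqref{eq:qw} with a smooth componentwise cutoff that is the identity on $Q$ and takes values in $2Q$. The bounds in Lemmas~\ref{lem:defect} and~\ref{lem:green}, applied with $2K_*$, then hold for all $q$.

Given $q_0$, consider the following fixed-point problem for $(q,f)$ on the whole time axis:
\begin{align*}
 q(t)&=q_0+\int_0^t\Psi(q)w\,ds,\qquad\text{where}\quad w(t)=\int_\R\Gamma(q(s);t-s)f(s)\,ds,\\
 f(t)&=G(U(q(t)))+\cN_2(q(t),w(t))+\int_\R\bigl[A(q(t))-A(q(s))\bigr]\Gamma(q(s);t-s)f(s)\,ds .
\end{align*}
A fixed point gives a mild solution of \eqref{eq:qw}. For suitable $C_1,C_2$ and small $\eps$, the right-hand side preserves the set of continuous pairs with $q(0)=q_0$, $\sup\|f\|\le C_1\eps$ and $\operatorname{Lip}q\le C_2\eps$.

Write $\|f\|_\kappa=\sup_te^{-\kappa|t|}\|f(t)\|$. If the arguments change by $(\delta q,\delta f)$, then $w$ and the new $q$ change by at most $C(\|\delta f\|_\kappa+\eps\|\delta q\|_\kappa)$ in this norm. The new $f$ changes by at most $C\eps(\|\delta f\|_\kappa+\|\delta q\|_\kappa)$. The map is thus a contraction for the distance $\|\delta f\|_\kappa+\sqrt\eps\,\|\delta q\|_\kappa$. Its fixed point depends on $q_0$ according to
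\begin{equation}\label{eq:lip}
 \|\delta q\|_\kappa\le2|\delta q_0|,\qquad
 \|\delta f\|_\kappa+\|\delta w\|_\kappa+\|\delta\dot q\|_\kappa\le C\eps|\delta q_0| .
\end{equation}
Define $W(q_0)=w(0)$ and $\eps\cF=\Psi W$. By uniqueness and invariance under time shifts, $w(t)=W(q(t))$ and $\dot q=\eps\cF(q)$. This proves the first assertion.

For the second, say that a function of $(t,q_0)$ is $O_*(b)$ if it is bounded by $Cb(1+|t|)$ and its Lipschitz constant in $q_0$ is at most $Cb(1+|t|)e^{\kappa|t|}$. Convolution with $e^{-2\kappa|t|}$ preserves such bounds. By \eqref{eq:lip}, $B(q(t))-B(q_0)=O_*(\eps\|B\|_{C^2})$ for every $C^2$ map $B$. The fixed-point equations then give $f(t)=G(U(q_0))+O_*(\eps^2)$, and hence
\[
 W=-A^{-1}G(U)+O(\eps^2)
\]
in the Lipschitz norm. Next, $DG(\phi)^*\psi_k=0$ and the decay of $\phi$ and $\psi_k$ imply $\Psi\,DG(U)=o(1)$ and $\Psi\,DU=I+o(1)$ in $C^1(Q)$. It follows that $\Psi A=-\Psi+o(1)$, so $-\Psi A^{-1}=\Psi+o(1)$. Therefore $\eps\cF=\Psi G(U)+o(\eps)$ in the Lipschitz norm, and Lemma~\ref{lem:defect} completes the proof.
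\end{proof}

\section{The heteroclinic cycle of a pair}\label{sec:pair}

In this section, we study \eqref{eq:lattice} for two neighboring pulses, which we call the outer and the inner pulse. Orient their axis from the outer to the inner one. Let $X$ and $\theta$ be the axial displacement and the phase of the inner pulse, and let $X-\ell$ and $\theta-\Phi$ be those of the outer pulse. With $H(\ell)+iJ(\ell)=\mu e^{-p\ell}$, the equations become
\begin{equation}\label{eq:pair}
\begin{aligned}
 \dot\ell&=2e^{-\ell}\sin\gamma\ell\,\cos\Phi, &\qquad \dot\Phi&=-2H(\ell)\sin\Phi,\\
 \dot X&=e^{-\ell}\sin(\Phi+\gamma\ell), & \dot\theta&=J(\ell)\cos\Phi-H(\ell)\sin\Phi .
\end{aligned}
\end{equation}
We abbreviate them as $\dot y=F(y)$ and $\dot c=F^c(y)$, where $y=(\ell,\Phi)$ and $c=(X,\theta)$.

Set $\rho=e^{-\pi/\gamma}$. The planar system for $y$ has the following four saddles, with $\Phi$ taken modulo $2\pi$. At each of them, $\dot X=0$ and $\dot\theta$ equals a constant frequency.
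\[
\begin{array}{c|c|c|c}
 \text{saddle}&\text{eigenvalue along }\ell&\text{eigenvalue along }\Phi&\text{frequency}\\\hline
 S_0=(0,0)&2\gamma&-2\alpha&\omega\\
 S_1=(\pi/\gamma,0)&-2\gamma\rho&2\alpha\rho&-\rho\omega\\
 S_2=(\pi/\gamma,\pi)&2\gamma\rho&-2\alpha\rho&\rho\omega\\
 S_3=(0,\pi)&-2\gamma&2\alpha&-\omega
\end{array}
\]
The lines $\Phi\in\pi\Z$ are invariant and carry the \emph{radial} connections $S_0\to S_1$ and $S_2\to S_3$. The lines $\gamma\ell\in\pi\Z$ are also invariant. They carry two \emph{angular} connections $S_1\to S_2$ and two angular connections $S_3\to S_0$, along which $\Phi$ changes by $\pi$ or by $-\pi$.

The midpoint $Y=X-\ell/2$ satisfies $\dot Y=e^{-\ell}\cos\gamma\ell\,\sin\Phi$. It is constant on radial connections, and
\begin{equation}\label{eq:drift}
 dY/d\Phi=-1/(2\alpha)\qquad\text{on angular connections.}
\end{equation}
Replacing $\ell$ by $\ell+2\pi/\gamma$ multiplies the right-hand side of \eqref{eq:pair} by $\rho^2$. This gives a second copy of the cycle, whose frequencies are multiplied by $\rho^2$. We use the same names for its saddles.

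Along each connection, one coordinate of $y$ is constant. We denote it by $y^\perp$ and the other one by $y^\parallel$. The linearized equation for $y^\perp$ decouples. Its coefficient is
\[
 \lambda^\perp=-2H(\ell)\cos\Phi\quad\text{(radial)},\qquad
 \lambda^\perp=2\gamma e^{-\ell}\cos\gamma\ell\,\cos\Phi\quad\text{(angular)}.
\]
The direction $y^\perp$ is stable at the initial saddle and unstable at the final one. Hence $\Lambda(t)=\exp(-\int_0^t\lambda^\perp)$ decays exponentially in both time directions. We define the Melnikov integral
\[
 I(\Omega)=\int_\R\Lambda(t)\,e^{pX(t)-i\theta(t)+i\Omega t}\,dt .
\]
Changing the origin of $t$, $X$ or $\theta$ multiplies $I(\Omega)$ by a nonzero number. Let $\cG$ be the set of $(\gamma,\alpha,\omega)$ with $\gamma,\alpha>0$ and $\omega\ne0$ such that $I(\rho^2\omega)$ and $I(\rho^{-2}\omega)$ are nonzero for all six connections of the first cycle.

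\begin{lemma}[{\bf Nonvanishing of the Melnikov integrals}]\label{lem:melnikov}
The set $\cG$ is open and dense in $(0,\infty)^2\times\R$.
\end{lemma}

\begin{proof}
The twelve integrals are continuous in the parameters, so $\cG$ is open. Fix $\gamma$. The radial orbits $y(t)$ do not depend on $(\alpha,\omega)$, and the angular ones do not after rescaling time by $\alpha$. The exponent of the integrand is then analytic in $(\alpha,\omega)$, with coefficients that grow at most linearly in $t$. Each integral is therefore real analytic in $(\alpha,\omega)\in(0,\infty)\times\R$. It suffices to show that it does not vanish identically, and we take $\omega=0$.

On a radial connection, $\theta$ varies by $O(\alpha)$, and we normalize $\theta(0)=0$. Let $X_-$ and $X_+$ be the limits of $X$ at the ends where $\ell=0$ and $\ell=\pi/\gamma$. Using $\alpha t$ as the variable of integration, we find
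\[
 \lim_{\alpha\to0}2\alpha I(0)=e^{pX_-}+\rho^{-1}e^{pX_+}.
\]
Since $X_+=X_-+\pi/(2\gamma)$, the second term has the larger modulus, and the limit is nonzero.

On an angular connection, we may take $\Lambda=|\sin\Phi|^{\gamma/\alpha}$, $X=-\Phi/(2\alpha)$ and $\theta=\Phi/2$. Then $I(0)$ is a nonzero multiple of
\[
 \frac\gamma\alpha\int_0^\pi(\sin\Phi)^{\gamma/\alpha-1}e^{-(p/\alpha+i)\Phi/2}\,d\Phi ,
\]
which tends to $1-i$ as $\alpha\to\infty$.
\end{proof}

Our last assumption, in force in the next two sections, is
\begin{itemize}
\item[(H3)] $(\gamma,\alpha,\omega)\in\cG$ and $\rho^2\le1/(256d)$.
\end{itemize}
Note that it implies $\pi/\gamma>3$.

\section{A projected boundary value problem on one time step}\label{sec:step}

We now split the lattice into weakly coupled pairs, and show that any number of pairs can make a transition during the same time step.

\subsection{Pairs and quartets}

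Let $\eta$ be a small positive integer power of $\rho^2$. Set $D=\log(1/\eta)$, so that $e^{-pD}=\eta$, and let
\[
 T=D^2,\qquad \delta=\eta T,\qquad \varsigma=\rho^{1/4}\eta^3 .
\]
From now on, constants are independent of $\eta$, $r$ and $N$, and $o(1)$ refers to $\eta\to0$.

Each $j$ with $n(j)=0$ labels a \emph{quartet} $j,\,j+e_1,\,j+2e_1,\,j+3e_1$, and the quartets partition $V$. The first two sites form the \emph{first pair}, and the last two form the \emph{second pair}. The two pairs are \emph{partners}, and their inner pulses are $j+e_1$ and $j+2e_1$. We write the four axial displacements $\xi_v\cdot e_1$, in this order, as
\[
 X_1-\ell_1,\qquad X_1,\qquad D-X_2,\qquad D-X_2+\ell_2 .
\]
With the phases, this defines the variables $(y,c)$ of each pair. First pairs will follow the first cycle, and second pairs its slower copy. For $m\ge2$, we write $\xi_v\cdot e_m=D_{n(v)}+b_{v,m}$, where
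\[
 D_0=0,\qquad D_1-D_0=D_3-D_2=3D+\frac{\pi}{4\gamma},\qquad D_2-D_1=4D .
\]
We work in the region
\begin{equation}\label{eq:region}
 |\ell|,|X|\le K_1:=10\,(1+\pi/\alpha+\pi/\gamma),\qquad \|b\|\le1 .
\end{equation}
Choose $K_*=K_*(\eta)$ so that $Q$ contains this region. Then choose $r_0=r_0(\eta)$ so that, for $r\ge r_0$, both errors in Proposition~\ref{prop:reduction} are at most $\eta^4$.

In the slow time $\eps t$, which we again call $t$, the equation $\dot q=\cF(q)$ takes the form
\begin{equation}\label{eq:system}
 \dot y=F(y)+\eta g+O(\eta^3),\qquad \dot c=F^c(y)+\eta g+O(\eta^3),\qquad \dot b=O(\eta^3).
\end{equation}
The remainders depend on all variables, and their Lipschitz constants are also $O(\eta^3)$. The term $g$ is the action of the partner on the inner pulse. If $(X^*,\theta^*)$ are the variables of the partner, then
\[
 g=(\Im Z,\ \Im\mu Z),\qquad Z=e^{p(X+X^*)+i(\theta^*-\theta)} .
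\]

We also need the leading term in the equation for $b$. A \emph{transverse bond} is an edge $(v,v')$ with $v'=v+e_m$, $m\ge2$ and $n(v)\in\{0,2\}$. Each pulse belongs to exactly one transverse bond in each direction $m\ge2$. The other edges in these directions contribute $O(\eta^4)$. With $\vartheta=\theta_{v'}-\theta_v$, \eqref{eq:lattice} gives
\begin{equation}\label{eq:transverse}
\begin{aligned}
 \dot b_{v,m}&=\varsigma\bigl[\sin(\vartheta-\pi/4)+O(\eta+\|b\|)\bigr],\\
 \dot b_{v',m}&=\varsigma\bigl[\sin(\vartheta+\pi/4)+O(\eta+\|b\|)\bigr].
\end{aligned}
\end{equation}

\subsection{The one-step problem}

An \emph{instruction} assigns to each pair a saddle $S$ of its cycle, and either tells the pair to rest at $S$ or selects a connection leaving $S$. In the second case, the pair is \emph{active}, and its partner is required to rest at $S_0$.

Let $\Omega$ be the frequency of $S$. Let $(y^0,c^0)$ be the selected solution of \eqref{eq:pair}, normalized so that $c^0(t)-(0,\Omega t)\to0$ as $t\to-\infty$. The \emph{reference motion} with transition time $\tau$ and initial value $c_0$ is
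\begin{equation}\label{eq:reference}
 y^{\rm ref}(t)=y^0(t-\tau),\qquad c^{\rm ref}(t)=c_0+(0,\Omega\tau)+c^0(t-\tau).
\end{equation}
For a resting pair, $y^0\equiv S$ and $\tau$ plays no role. For an active pair, the integral of $\Lambda(t-\tau)g^\perp$ over $\R$ along the reference motion is
\begin{equation}\label{eq:M}
 M(\tau,c_0)=\Im\Bigl(\mu^\perp I(\Omega^*)\,e^{p(X_0+X_0^*)+i(\theta_0^*-\theta_0)}\,e^{i(\Omega^*-\Omega)\tau}\Bigr).
\end{equation}
Here $\Omega^*$ is the frequency of the partner, $\mu^\perp=\mu$ for a radial connection, and $\mu^\perp=1$ for an angular one.

For a first pair, $\Omega^*=\rho^2\omega$. For a second pair, $\Omega^*=\omega$, and a rescaling of time identifies $I(\Omega^*)$ with a nonzero multiple of the integral $I(\rho^{-2}\omega)$ of the first cycle. In both cases, (H3) gives $I(\Omega^*)\ne0$ and $\Omega^*\ne\Omega$. The zeros of $M(\cdot,c_0)$ thus form an arithmetic progression with spacing $\pi/|\Omega^*-\Omega|$. At these zeros, $|\partial_\tau M|$ is bounded below uniformly in the region \eqref{eq:region}.

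At $t=0$, let $y^s,y^u$ denote the stable and unstable coordinates of $y$ relative to the initial saddle. At $t=T$, they refer to the final saddle.

\begin{proposition}[{\bf One-step bound}]\label{prop:step}
Let $\eta$ be small. Fix an instruction and values $\bar c$ with $|\bar X|\le K_1/2$ for all pairs. For each active pair, fix a zero $\bar\tau\in[T/3,2T/3]$ of $M(\cdot,\bar c)$. For all boundary data satisfying
\[
 \|y^s(0)\|\le\delta,\qquad\|y^u(T)\|\le\delta,\qquad \|c(0)-\bar c\|\le\eta^{1/2},\qquad\|b(0)\|\le\tfrac12,
\]
system \eqref{eq:system} has a solution on $[0,T]$ with the following properties.
\begin{itemize}
\item[(i)] The variables $(y,c)$ stay within $\eta^{1/4}$ of the reference motion defined by $(\bar\tau,\bar c)$.
\item[(ii)] $\|y^u(0)\|\le\delta$ and $\|y^s(T)\|\le\delta$.
\item[(iii)] As functions of the data, $(y^s,c,b)(T)$ has Lipschitz constant at most $\eta^{-1/8}$, and $y^u(0)$ has Lipschitz constant at most $\eta^{1/2}$.
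\end{itemize}
\end{proposition}

\begin{proof}
We write $\lesssim$ for an inequality up to a factor $CT^C$, and $\kappa$ for a small positive constant. Note that $e^{-\kappa T}$ is smaller than every power of $\eta$. Fix transition times with $\|\tau-\bar\tau\|\le1$, take $c_0=c(0)$ in \eqref{eq:reference}, and put $y=y^{\rm ref}+\zeta$. Then
\[
 \dot\zeta=DF(y^{\rm ref})\zeta+f,\qquad f=O(|\zeta|^2)+\eta g+O(\eta^3).
\]

We first solve the linear problem, in which $f$ is given. For a resting pair, we integrate the stable coordinate forward from $0$ and the unstable coordinate backward from $T$. For an active pair, the two boundary conditions are $\zeta^\perp(0)=y^s(0)$ and $\zeta^\perp(T)=y^u(T)$. We introduce a real multiplier $\varkappa$ and solve the triangular system
\[
 \dot\zeta^\perp=\lambda^\perp\zeta^\perp+f^\perp-\varkappa\Lambda,\qquad
 \dot\zeta^\parallel=\lambda^\parallel\zeta^\parallel+\lambda'\zeta^\perp+f^\parallel,\qquad \zeta^\parallel(\bar\tau)=0 .
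\]
The coefficients and $\Lambda$ are evaluated at $t-\tau$. The off-diagonal coefficient $\lambda'$ is zero for radial connections and equals $-2H'(\ell)\sin\Phi$ for angular ones, so $|\lambda'|\le Ce^{-\kappa|t-\tau|}$. Since $(\Lambda\zeta^\perp)'=\Lambda(f^\perp-\varkappa\Lambda)$, both boundary conditions hold exactly when
\begin{equation}\label{eq:multiplier}
 \varkappa\int_0^T\Lambda^2\,dt=\int_0^T\Lambda f^\perp\,dt+\Lambda(-\tau)y^s(0)-\Lambda(T-\tau)y^u(T).
\end{equation}
We estimate $\zeta^\perp$ by integrating from the endpoints toward $\bar\tau$, and $\zeta^\parallel$ by integrating away from $\bar\tau$. In these directions, both propagators decay exponentially. Hence
\[
 \|\zeta\|\le C\bigl(\|f\|+\|y^s(0)\|+\|y^u(T)\|\bigr),
\]
and the derivative of the solution operator with respect to $\tau$ is $\lesssim1$.

Next, we combine this solution operator with the equations for $c$ and $b$, integrated from $t=0$. For a suitable $C$, this defines a map of the set
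\[
 \|\zeta\|\le C\delta,\qquad\|c-c^{\rm ref}\|\le\eta^{1/2},\qquad\|b-b(0)\|\le\eta^{1/2}
\]
into itself, and this set lies in the region \eqref{eq:region}. The new $\zeta$ has Lipschitz constant $\lesssim\eta$ in $(\zeta,c,b)$. The new $(c,b)$ has Lipschitz constant $\lesssim1$ in $\zeta$ and $\lesssim\eta$ in $(c,b)$. The map is therefore a contraction for the norm $\|\zeta\|+\eta^{1/2}\|(c,b)\|$. At its fixed point, $\zeta$ and $c-c^{\rm ref}$ have size $\lesssim\eta$. Their Lipschitz constants are $\lesssim\eta$ in $(\tau,c(0),b(0))$ and $\lesssim1$ in $(y^s(0),y^u(T))$.

It remains to make all multipliers vanish. By \eqref{eq:multiplier} and these bounds,
\[
 \eta^{-1}\varkappa\int_0^T\Lambda^2\,dt=M(\tau,c(0))+E,
\]
where $E$ has size $\lesssim\eta$, and has Lipschitz constant $\lesssim\eta$ in $\tau$ and $\lesssim1$ in the data. For each active pair, $M$ depends on $\tau$ only through the transition time of that pair. Consequently, the componentwise map
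\[
 \tau\mapsto\tau-\frac{M(\tau,c(0))+E}{\partial_\tau M(\bar\tau,\bar c)}
\]
is a contraction of the ball $\|\tau-\bar\tau\|\le\eta^{1/3}$. Its fixed point gives a solution of \eqref{eq:system} that satisfies (i). This solution has Lipschitz constant $\lesssim1$ in the data, which proves the first part of (iii).

Finally, along this solution, $f=O(\eta)$ and $f$ has Lipschitz constant $\lesssim\eta$ in the data. Each of $y^u(0)$ and $y^s(T)$ is an integral of $f$ against an exponentially decaying kernel, plus terms that contain a factor $e^{-\kappa T}$. The latter come from the boundary data, from the distance of $y^{\rm ref}$ to the saddle, and from the product of the kernel with $\lambda'$. Thus both quantities are $O(\eta)$, with Lipschitz constant $\lesssim\eta$. This proves (ii) and the second part of (iii).
\end{proof}

\section{Several steps: confinement and entropy}\label{sec:several}

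In this section, we concatenate the steps and choose the instructions so that the solution never leaves the region \eqref{eq:region}.

\subsection{Concatenation}

Given a saddle for each pair, a \emph{disc} is the graph of a map $y^u\mapsto(y^s,c,b)$ on $\|y^u\|\le\delta$, with $\|y^s\|\le\delta$ and with Lipschitz constant at most $\eta^{-1/4}$. Its \emph{center} is the point with $y^u=0$. On a disc, $c$ and $b$ differ from their values at the center by at most $\eta^{-1/4}\delta\le\eta^{1/2}$.

\begin{lemma}[{\bf Propagation of discs}]\label{lem:disc}
Consider a disc whose center satisfies $|X|\le K_1/2$ and $\|b\|\le1/4$, and let $\bar c$ be the value of $c$ there. Choose an instruction starting at the saddles of the disc, and zeros $\bar\tau$ as in Proposition~\ref{prop:step}. Then there is a disc at the final saddles such that each of its points is the endpoint of a solution on $[0,T]$ that starts in the given disc and satisfies Proposition~\ref{prop:step}(i).
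\end{lemma}

\begin{proof}
Fix $y^u(T)$. Given a point of the disc, use its coordinates $(y^s,c,b)$ as the remaining data in Proposition~\ref{prop:step}, and read off $y^u(0)$. By (ii) and (iii), this is a contraction of the ball $\|y^u\|\le\delta$, with constant $\eta^{1/4}$. Its fixed point gives a solution that starts in the disc. This fixed point has Lipschitz constant at most $2\eta^{1/2}$ in $y^u(T)$, so the data have Lipschitz constant at most $1$. By (ii) and (iii) again, the endpoints form a disc.
\end{proof}

We start with the disc at $S_0$ on which $y^s=0$, $b=0$ and $c$ is constant, with $Y=0$ at the center. We apply Lemma~\ref{lem:disc} repeatedly, making each choice by reading the center of the current disc. After finitely many steps, each point of the last disc is the endpoint of a solution that passes through all previous discs. We call such a solution \emph{admissible}.

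\subsection{Choice of the instructions}

A \emph{tour} of a pair consists of the four steps $S_0\to S_1\to S_2\to S_3\to S_0$. At each angular connection, we select the direction in which $Y$ initially moves toward zero. By \eqref{eq:drift}, $Y$ then changes by $\pi/(2\alpha)+o(1)$ in that direction.

\paragraph{Setting the phases.}
Consider the last step of a tour. By \eqref{eq:reference}, the final phase of the reference motion is a constant minus $2\omega\bar\tau$ for a first pair, and a constant minus $2\rho^2\omega\bar\tau$ for a second pair, up to $o(1)$. In both cases, consecutive zeros of \eqref{eq:M} differ by $\pi/(|\omega|(1+\rho^2))$. Moving to the next zero thus rotates the final phase by a fixed angle, whose absolute value modulo $2\pi$ is $2\pi\rho^2/(1+\rho^2)$. The number of available zeros tends to infinity with $T$.

Now let all first pairs make a tour, and then all second pairs. By the preceding remark, the phases at the end of these eight steps can be placed within $2\pi\rho^2+o(1)$ of arbitrary targets. For first pairs, we take into account the known rotation $4\omega T$ during the last four steps.

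\paragraph{Stages.}
A transverse bond in direction $m$ joins pairs of the same type in the quartets $j$ and $j+e_m-e_1$. When both pairs rest at $S_0$, they have the same frequency, and the two pulses of each pair are in phase up to $o(1)$. The angle $\vartheta$ in \eqref{eq:transverse} then changes by $o(1)$ in each step. For $\vartheta=0,\pi/2,\pi,3\pi/2$, the two sines in \eqref{eq:transverse} have absolute value $1/\sqrt2$, and their signs are
\begin{equation}\label{eq:signs}
 (-,+),\qquad(+,+),\qquad(+,-),\qquad(-,-).
\end{equation}

Fix $m\in\{2,\dots,d\}$ and $\iota\in\{0,1\}$. Match each quartet $j$ such that $j_m\equiv\iota\pmod2$ with the quartet $j+e_m-e_1$. Every quartet is matched exactly once. We call the transverse bonds between matched quartets \emph{selected}. Define the \emph{color} of a quartet as
\[
 \Bigl\lfloor\frac{j_m-\iota}2\Bigr\rfloor+\sum_{l\notin\{1,m\}}j_l\pmod2 .
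\]
It is $N$-periodic, since $4$ divides $N$. Selected bonds join quartets of the same color, and all other transverse bonds join quartets of opposite colors.

Let $n_1=256d$. The \emph{stage} $(m,\iota)$ consists of two halves.
\begin{enumerate}
\item For each selected bond, read the signs of $b_{v,m}$ and $b_{v',m}$. Use \eqref{eq:signs} to choose an angle $\vartheta$ that pushes both toward zero. Assign the targets $0$ and $\vartheta$ to the pairs containing $v$ and $v'$. Set all phases to their targets in eight steps, and let all pairs rest for $n_1$ steps.
\item Add $\pi$ to the targets in all quartets of color $1$. Set the phases to the new targets in eight steps, and rest for $n_1$ steps.
\end{enumerate}
The leading forces in the two resting periods agree on selected bonds and cancel on all other transverse bonds.

\paragraph{Epochs.}
An \emph{epoch} begins with four coding steps, for which one bit is prescribed for each quartet. The first pair makes a tour if its bit is $1$ and rests if its bit is $0$, while the second pair rests. The epoch continues with the $2(d-1)$ stages in a fixed order. Its total number of steps depends only on $d$.

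\begin{lemma}[{\bf Confinement}]\label{lem:confinement}
For small $\eta$ and arbitrary bits, the construction can be continued for any number of epochs. Every admissible solution satisfies $|Y|\le\pi/\alpha$ and $\|b\|\le2\eta^{1/2}$.
\end{lemma}

\begin{proof}
We argue by induction on the steps. As long as the two bounds hold, the hypotheses of Lemma~\ref{lem:disc} are satisfied, and \eqref{eq:transverse} gives $\|\dot b\|\le2\varsigma$ during the next step.

If $|Y|\le\pi/\alpha$ before an angular connection, then $|Y|\le\pi/(2\alpha)+o(1)$ after it. Every pair takes such a connection in every epoch, and $Y$ changes by $o(1)$ in each other step. Hence $|Y|\le\pi/(2\alpha)+o(1)$ throughout.

Set $B=n_1T\varsigma$. During the resting periods of a stage, each angle $\vartheta$ is within $4\pi\rho^2+o(1)$ of its target. Each bracket in \eqref{eq:transverse} is thus within $14\rho^2$ of its ideal value. A stage therefore changes a selected coordinate $b_{v,m}$ by $\pm\sqrt2B$, and leaves the other coordinates unchanged, up to an error of at most $(32/n_1+28\rho^2)B$. The coding steps contribute at most $8B/n_1$. By (H3), the errors over the length of one epoch add up to at most
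\[
 2d\,(32/n_1+28\rho^2)\,B\le B/2 .
\]
Each coordinate $b_{v,m}$ is selected exactly once per epoch. If $|b_{v,m}|>\eta^{1/2}$ at the start of that stage, its sign agrees with the sign read at the center of the disc. In this case, $|b_{v,m}|$ is smaller one epoch later. In every case, $b_{v,m}$ changes by $O(B)$ within an epoch. It follows that $\|b\|\le\eta^{1/2}+O(B)\le2\eta^{1/2}$.
\end{proof}

\subsection{The entropy bound}

\begin{theorem}[{\bf Criterion for extensive chaos}]\label{thm:criterion}
Let $d\ge2$ and assume (H1)--(H3). There are positive constants $h_0,\delta_0,M_0,L_0$ with the following property. For all $L,t_*\ge L_0$, equation \eqref{eq:PDE} has at least $\exp(h_0L^dt_*)$ solutions on $\R^d\times\R$ that are $L$-periodic in each space variable and bounded by $M_0$, and any two of them satisfy
\[
 \max_{[0,L]^d\times[0,t_*]}\bigl||u|-|u'|\bigr|\ge\delta_0 .
\]
\end{theorem}

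\begin{proof}
Fix a small $\eta$, and then a large $r_0$. Every large $L$ can be written as $Nr$, with $N$ a multiple of $20$ and $r\in[r_0,r_0+1]$. For these $r$, the duration of an epoch in the original time variable is at most a constant $t_1$. A period cell contains $N^d/5$ quartets. We prescribe their bits in the first $\lfloor t_*/t_1\rfloor$ epochs after time zero, and set all other bits to zero. The number of choices is
\[
 2^{(N^d/5)\lfloor t_*/t_1\rfloor}\ge\exp(h_0L^dt_*)
\]
for some $h_0>0$ and all large $t_*$.

For each choice and each $k\ge1$, run the construction from $k$ epochs before time zero until $k$ epochs after $t_*$, and take an admissible solution. By Lemma~\ref{lem:confinement} and Proposition~\ref{prop:reduction}, it gives an $L$-periodic solution $U(q)+W(q)$ of \eqref{eq:PDE} with a uniform bound $M_0$.

Suppose that two choices differ in some quartet and epoch. After the first coding step of that epoch, the two values of $\ell_1$ differ by $\pi/\gamma+o(1)>2$. Hence the centers of one of the pulses, in the two solutions, are more than $1$ apart. We evaluate both solutions at one of these centers. If $r_0$ is large, the other pulses and $W$ contribute arbitrarily little, and the moduli differ by at least
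\[
 \delta_0=\tfrac12\Bigl(|\phi(0)|-\sup_{|x|\ge1}|\phi(x)|\Bigr)>0 .
\]
Finally, let $k\to\infty$. By parabolic regularity, along a subsequence these finitely many solutions converge locally uniformly to solutions defined for all time. The bound and the separation pass to the limit.
\end{proof}

\section{Application to the cubic--quintic equation}\label{sec:application}

It remains to verify (H1)--(H3) for \eqref{eq:CGL}. We use the normalized equation
\begin{equation}\label{eq:normalized}
 u_t=e^{i\nu_0}\bigl(\Delta u-(1+i\gamma)^2u+(1+i\nu_1)|u|^2u-(s+i\nu_2)|u|^4u\bigr).
\end{equation}
The parameters are $s\in(0,s_*)$, where $s_*=3/16$, and a small vector $\nu=(\nu_0,\nu_1,\nu_2)\in\R^3$. The number $\gamma$ will be determined together with the pulse.

\subsection{Pulses near the real ground state}

The following facts are Theorems 2 and 4 of \cite{LRN}, for the cubic--quintic nonlinearity and after a rescaling.
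\begin{itemize}
\item[(R1)] For $d\ge2$ and $s\in(0,s_*)$, the equation $\Delta R-R+R^3-sR^5=0$ has a unique positive radial solution $R=R_s$ that tends to zero at infinity. It is decreasing. The operators
\[
 L_+=-\Delta+1-3R^2+5sR^4,\qquad L_-=-\Delta+1-R^2+sR^4
\]
satisfy $\ker L_+=\operatorname{span}\{\partial_1R,\dots,\partial_dR\}$ and $\ker L_-=\operatorname{span}\{R\}$.
\item[(R2)] Define $r_s$ by $R(r_s)=1/2$. As $s\uparrow s_*$, the product $(s_*-s)r_s$ has a positive limit, and $R(x)-R_*(|x|-r_s)\to0$ uniformly. Here $R_*$ is a one-dimensional front that decreases strictly from $2$ to $0$.
\end{itemize}
We write $P_k=\int_{\R^d}R^k$.

\begin{lemma}[{\bf Continuation of the pulse}]\label{lem:pulse}
Near each point $(s,0)$, there are a number $\gamma$ and a radial steady state $\phi$ of \eqref{eq:normalized} satisfying (H1) and (H2). The numbers $\gamma,\alpha,\omega$ are real analytic in $(s,\nu)$. At $\nu=0$,
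\begin{equation}\label{eq:real}
 \phi=R,\qquad\gamma=\alpha=0,\qquad\omega=-\frac{\int|\nabla R|^2}{d\,P_2},\qquad
 (\partial_{\nu_1}\gamma,\partial_{\nu_2}\gamma)=\frac{(P_4,-P_6)}{2P_2}.
\end{equation}
\end{lemma}

\begin{proof}
We work with radial functions in the supremum norm with weight $e^{0.9|x|}$, and impose $\Im\int\phi R=0$. At $\nu=0$, $\gamma=0$ and $\phi=R$, the derivative of the steady equation with respect to $(\Re\phi,\Im\phi,\gamma)$ is
\[
 (f,g,\gamma')\mapsto(-L_+f,\ -L_-g-2\gamma'R).
\]
It is invertible by (R1), so the analytic implicit function theorem gives $\phi$ and $\gamma$. Pairing the imaginary part of the differentiated equation with $R$ gives the derivatives of $\gamma$.

At $\nu=0$, we have $DG(R)=\operatorname{diag}(-L_+,-L_-)$. Its spectrum outside $(-\infty,-1]$ consists of isolated, real, semisimple eigenvalues, and zero has multiplicity $d+1$. For small $\nu$, the spectrum near the imaginary axis still has total multiplicity $d+1$. It is accounted for by the kernel vectors $i\phi$ and $\partial_m\phi$. The inequality for $|\phi|$ also persists, so (H1) holds.

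The functions $\psi_k$ are analytic in the parameters in the same weighted norm, and hence so are $\beta_0$ and $\beta_1$. At $\nu=0$,
\[
 \psi_0=\frac{iR}{P_2},\qquad\psi_1=-\frac{d\,\partial_1R}{\int|\nabla R|^2}.
\]
By \eqref{eq:tail}, $R'/R\to-1$ at infinity and $\beta_1\ne0$. Formula \eqref{eq:mu} gives the values of $\alpha$ and $\omega$.
\end{proof}

\begin{lemma}[{\bf Independence of the interaction coefficients}]\label{lem:jacobian}
At $\nu=0$, the Jacobian determinant of $(s,\nu_1,\nu_2)\mapsto(\gamma,\alpha,\omega)$ is nonzero for all $s$ outside a discrete subset of $(0,s_*)$.
\end{lemma}

We prove this lemma in Appendix~\ref{app:jacobian}.

\subsection{Positive entropy per unit volume}

Let $\mathcal R$ be the set of real coefficient vectors $(\lambda_0,\lambda_1,\lambda_3,\lambda_5)$ with
\[
 \lambda_0>0,\qquad\lambda_1<0,\qquad\lambda_3>0,\qquad\lambda_5<0,\qquad 16\lambda_1\lambda_5<3\lambda_3^2 .
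\]

\begin{theorem}[{\bf Extensive chaos in the cubic--quintic equation}]\label{thm:main}
Let $d\ge2$. There is an open set $\mathcal O\subset\C^4$, whose closure contains $\mathcal R$ and on which $\Re\lambda_0>0>\Re\lambda_5$, with the following property. For each coefficient vector in $\mathcal O$, there are $h_0,\delta_0,M_0,L_0>0$ such that, for all $L,t_*\ge L_0$, equation \eqref{eq:CGL} has at least
\[
 \exp(h_0L^dt_*)
\]
solutions on $\R^d\times\R$ that are $L$-periodic, are bounded by $M_0$, and have moduli that are pairwise $\delta_0$-separated in the supremum norm on $[0,L]^d\times[0,t_*]$.
\end{theorem}

A global attractor contains all bounded solutions that are defined for all time. Theorem~\ref{thm:main} therefore gives $h\ge h_0>0$ in \eqref{eq:entropy}. It also shows that the topological entropy on the torus of side $L$ is at least $h_0L^d$ for every $L\ge L_0$. Since the moduli are separated, both bounds survive in the quotient by the phase symmetry.

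\begin{proof}
Let $s$ be outside the discrete set of Lemma~\ref{lem:jacobian}. Then $(\gamma,\alpha,\omega)$ is an open map of the parameters near $(s,0)$, and it sends this point to $(0,0,\omega(s))$. By Lemma~\ref{lem:melnikov}, the open set $\cG\cap\{\rho^2<1/(256d)\}$ accumulates at $(0,0,\omega(s))$. Its preimage is therefore an open set of parameters that accumulates at $(s,0)$. On this set, Theorem~\ref{thm:criterion} applies to \eqref{eq:normalized}.

The conclusion is preserved by the change of variables $u\mapsto A_1e^{i\Omega t}u(A_2x,A_3t)$, with $A_1,A_2,A_3>0$ and $\Omega\in\R$. This change turns \eqref{eq:normalized} into \eqref{eq:CGL} with
\[
 (\lambda_0,\lambda_1,\lambda_3,\lambda_5)=(0,i\Omega,0,0)+A_3e^{i\nu_0}\Bigl(\frac1{A_2^2},\ -p^2,\ \frac{1+i\nu_1}{A_1^2},\ -\frac{s+i\nu_2}{A_1^4}\Bigr).
\]
For $\Omega=0$ and $\nu=0$, the parameters $(A_1,A_2,A_3,s)$ map diffeomorphically onto $\mathcal R$, with $s=\lambda_1\lambda_5/\lambda_3^2$. At these points, the derivative of the four imaginary parts with respect to $(\Omega,\nu)$ is invertible. The map from the eight real parameters to $\C^4$ is thus a local diffeomorphism. Taking images, we obtain an open set whose closure contains a dense subset of $\mathcal R$, and hence all of $\mathcal R$.
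\end{proof}

\section{Conclusion}

We have shown that the unforced cubic--quintic complex Ginzburg--Landau equation is extensively chaotic in every dimension $d\ge2$, and that arbitrarily small imaginary parts in the coefficients suffice. The general criterion in Theorem~\ref{thm:criterion} requires only a nondegenerate radial pulse and open conditions on three numbers read from its tail and from the adjoint kernel. It does not require a chaotic localized solution as an input.

The solutions that we construct are selected by projected boundary conditions, and we make no claim about typical initial data. The lower bound $h_0$ is very small. Our argument also uses the linear stability of the zero state, so it does not cover the supercritical cubic equation in dimension $d\ge2$. Treating that equation, and finding chaos that is both extensive and attracting, are natural next problems.

\appendix
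\section{Proof of Lemma~\ref{lem:jacobian}}\label{app:jacobian}

By \eqref{eq:real}, the determinant is, up to sign, the product of $\omega'(s)$ and $\det\partial(\gamma,\alpha)/\partial(\nu_1,\nu_2)$. Both factors are real analytic on $(0,s_*)$, so it suffices to show that neither vanishes identically. We first obtain a formula for the second factor, and then let $s\uparrow s_*$. In this appendix, $r=|x|$.

\subsection{First-order expansion}

Fix $s$, take $\nu_0=0$, and set $k=P_4/P_6$. By \eqref{eq:real}, the equation $\gamma=0$ defines a curve $(\nu_1,\nu_2)=t(1,k)+O(t^2)$. The second factor is nonzero exactly when $d\alpha/dt\ne0$ at $t=0$ along this curve.

Let $F_1=R^2-kR^4$, so that $\int F_1R^2=0$. Along the curve, $\phi=Re^{it\Theta}+O(t^2)$, where $\Theta$ is bounded and radial and solves
\begin{equation}\label{eq:Theta}
 (r^{d-1}R^2\Theta')'=-r^{d-1}F_1R^2 .
\end{equation}
Put $\mathcal Kf=2R\nabla\Theta\cdot\nabla(f/R)$. In the coordinates $w=e^{it\Theta}(f+ig)$, the operator $DG(\phi)$ is
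\[
 \begin{pmatrix}-L_+&-t\mathcal K\\ t(\mathcal K+2R^2-4kR^4)&-L_-\end{pmatrix}+O(t^2).
\]
We have $\mathcal K^*f=-2R^{-1}\operatorname{div}(Rf\nabla\Theta)$, and in particular $\mathcal K^*R=2F_1R$. Up to nonzero real factors and terms $O(t^2)$, the adjoint null vectors are therefore
\[
 \psi_0=e^{it\Theta}(iR+tf_1),\qquad \psi_1=e^{it\Theta}\bigl(\partial_1R+itR\chi(r)x_1/r\bigr),
\]
where $L_+f_1=4R^3-6kR^5$ and $L_-(R\chi x_1/r)=-\mathcal K^*\partial_1R$. Since $L_+R=-2R^3+4sR^5$ and $L_+\partial_sR=-R^5$, the first equation gives
\[
 f_1=-2R+(6k-8s)\,\partial_sR .
\]
The second equation reads
\begin{equation}\label{eq:chi}
 \bigl(r^{d-1}R^2(\chi'+2\Theta'R'/R)\bigr)'=(d-1)r^{d-3}R^2\chi,\qquad\chi(0)=0 .
\end{equation}

Along the curve, $p=1$ is fixed. Hence \eqref{eq:farfield} also applies to the $t$-derivatives of the $\psi_k$, and we may differentiate the limit in \eqref{eq:mu}. Let $\mathsf K(s)=\lim_{r\to\infty}R/g_1>0$, and define
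\[
 \mathsf A_0=\lim_{r\to\infty}\frac{f_1}R=-2+(6k-8s)\frac{\mathsf K'(s)}{\mathsf K(s)},\qquad
 \mathsf A_1=\lim_{r\to\infty}\chi .
\]
Up to a nonzero real factor,
\[
 \bar\mu=\frac{i+t\mathsf A_0}{-1+it\mathsf A_1}+O(t^2)=-i-t(\mathsf A_0-\mathsf A_1)+O(t^2).
\]
For the second factor, it thus suffices to find $s$ with $\mathsf A_0>\mathsf A_1$.

We claim that
\begin{equation}\label{eq:A1}
 \mathsf A_1\le2\int_0^\infty|\Theta'R'/R|\,dr .
\end{equation}
Suppose that $\mathsf A_1>0$, and let $r_1\ge0$ be the last zero of $\chi$. On $(r_1,\infty)$, the expression differentiated in \eqref{eq:chi} is increasing and tends to zero, so it is negative. Therefore $\chi'\le2|\Theta'R'/R|$ on this interval, and integration proves \eqref{eq:A1}.

\subsection{The limit of large radius}

Let $s\uparrow s_*$, and let $c$ and $C$ denote positive constants independent of $s$. For $r\ge r_s$, the nonnegative function $\Xi=-R'/R$ satisfies
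\[
 \Xi'=\Xi^2-\frac{d-1}r\,\Xi-(1-R^2+sR^4)\le\Xi^2-\frac34 .
\]
If $\Xi<1/2$ at some point, then $\Xi$ would later become negative. Hence $\Xi\ge1/2$. Once $r_s\ge d$, this implies
\begin{equation}\label{eq:outside}
 \int_r^\infty\varrho^{d-1}R(\varrho)^4\,d\varrho\le r^{d-1}R(r)^4\qquad(r\ge r_s).
\end{equation}
By (R2) and \eqref{eq:outside}, $P_4$ and $P_6$ are asymptotic to $2^4$ and $2^6$ times the volume of the ball of radius $r_s$. In particular, $k\to1/4$ and $6k-8s\to0$.

The energy and Pohozaev identities for $R$ combine to give
\begin{equation}\label{eq:pohozaev}
 (6k-8s)P_6=\frac{24}d\int|\nabla R|^2 .
\end{equation}
Since $P_6\le CP_2$, \eqref{eq:real} and \eqref{eq:pohozaev} show that $\omega(s)\to0$. As $\omega(s)<0$, the derivative $\omega'$ does not vanish identically.

Next, we bound $\mathsf A_1$ from above. For $r\ge r_s$, \eqref{eq:Theta} and \eqref{eq:outside} give $|\Theta'|\le CR^2$. This region contributes $O(1)$ to \eqref{eq:A1}. For $r\le r_s$, we integrate \eqref{eq:Theta} from the origin and obtain
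\[
 |\Theta'(r)|\le C\int_0^{r_s}|F_1|\,d\varrho=o(r_s).
\]
The last estimate follows from (R2), because $R^2-kR^4$ vanishes at $R=2$ and $k=1/4$. Since $\int_0^{r_s}|R'/R|\,dr=\log(2R(0))\le C$, we conclude that $\mathsf A_1\le o(r_s)$.

Finally, we bound $\mathsf A_0$ from below. By (R2), $R$ drops by at least a fixed amount on $[r_s-1,r_s]$, so $\int|\nabla R|^2\ge cr_s^{d-1}$. Then \eqref{eq:pohozaev} gives $6k-8s\ge c/r_s$. For $r\ge r_s$, we have $-\Delta R+R\ge0$, and the maximum principle gives $R\ge g_1/(2g_1(r_s))$ there. Consequently,
\[
 \log\mathsf K(s)\ge r_s-C\ge\frac c{s_*-s}.
\]
It follows that there is a sequence $s\uparrow s_*$ along which
\[
 \frac{\mathsf K'(s)}{\mathsf K(s)}\ge\frac c{2(s_*-s)^2},
\]
since integrating the opposite inequality would contradict the preceding bound. By (R2), along this sequence $\mathsf A_0\ge c'r_s-2$ for some $c'>0$. Thus $\mathsf A_0>\mathsf A_1$ for its terms close to $s_*$, which completes the proof. \qed

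\end{document}
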